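\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\mbox{ }\hfill$\Box$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\CA}[1]{\Pi^1_{#1}\mbox{-}\mathrm{CA}_0}
\newcommand{\Th}{\mathsf{T}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\Rthree}{\mathcal{R}_3}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Acc}{\operatorname{Acc}}
\newcommand{\mv}{\rightsquigarrow}
\newcommand{\down}[1]{{\downarrow_{#1}}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\res}{{\restriction}}

\begin{document}

\title{A Kruskal Theorem for Patterns of Resemblance\\ beyond $\Pi^1_2$-Comprehension}
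\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that convex patterns of any fixed finite order are well-quasi-ordered under coverings. At order $3$ this theorem on finite trees is unprovable in $\CA2$, and so is its finite form, while each case of bounded $<_3$-depth is provable. We also show that the ordinals denoted by pure patterns in $\Rthree$ reach the proof-theoretic ordinal of $\CA2$.
\end{abstract}

\section{Introduction}

Well-quasi-ordering theorems for finite trees are among the best known mathematical statements that strong axiom systems fail to prove. Kruskal's theorem \cite{Kr60} is unprovable in $\mathrm{ATR}_0$. Friedman's version with the gap condition is unprovable in $\CA1$ \cite{S85}, as is the graph minor theorem \cite{FRS87}. K\v r\'\i\v z \cite{K89} extended the gap theorem to ordinal labels.

All these results stay close to $\Pi^1_1$-comprehension. Freund \cite{F21} derived even a uniform version of K\v r\'\i\v z's theorem from $\Pi^1_1$-transfinite recursion; for the graph minor theorem see \cite{KR19}. The far stronger principle of $\Pi^1_2$-comprehension is equivalent to the minimal bad array lemma \cite{FPS23}, but that lemma asserts the existence of infinite objects. In this article we prove a Kruskal theorem for finite trees that is unprovable in $\CA2$. We know of no earlier well-quasi-ordering theorem for finite structures with this property.

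\subsection*{Patterns and coverings}

Our trees come from Carlson's patterns of resemblance \cite{C01,C09}. Following \cite{W21}, a \emph{(pure) pattern of order $n$} is a finite set with a linear order ${\le}={\le_0}$ and forests $\le_1,\ldots,\le_n$ such that, for $1\le k\le n$, we have ${\le_k}\subseteq{\le_{k-1}}$ and
\[a\le_{k-1}b\le_{k-1}c\ \ \&\ \ a\le_k c\quad\Rightarrow\quad a\le_k b.\]
Thus $\le_1$ is an ordered forest, listed depth first by $\le$. A \emph{covering} is a strictly increasing map $h$ such that $a\le_kb$ implies $h(a)\le_kh(b)$ for every $k$. If the points carry labels from a quasi-order, the label of $h(a)$ must be at least that of $a$.

Carlson \cite{C16} proved that patterns of order $2$ are well-quasi-ordered under coverings. He and Wilken showed independently that $\CA1$ does not prove this \cite{C16b,W18}. At order $3$ the statement is false, see Section \ref{prelim}. It is restored by the following condition, which holds automatically for $n\le2$.

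\begin{defi}
A pattern is {\bf convex} if, for every $k$, $a\le_1b\le_1c$ and $a\le_kc$ imply $a\le_kb$.
\end{defi}

In a convex pattern the $<_k$-predecessors of a point form a stack. On passing to a child, one either pushes the parent or pops some entries, possibly none.

\subsection*{Results}

\begin{theo}\label{wqo}
Let $n\ge1$ and let $Q$ be a well-quasi-order. The $Q$-labelled convex patterns of order $n$ are well-quasi-ordered under coverings. For patterns in which $\le_1$ is a tree, the coverings may be required to preserve $\le_1$-infima.
\end{theo}

For $n=1$ this is Kruskal's theorem, and for $n=2$ it contains Carlson's. Write $\#P$ for the number of points of $P$. By K\"onig's lemma, the unlabelled case of order $3$ implies the following arithmetical statement.
\begin{quote}
(FF) For every $K$ there is $M$ such that, whenever $P_0,\ldots,P_M$ are convex patterns of order $3$ with $\#P_i\le K(i+1)$, some $P_i$ has a covering into a later $P_j$.
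\end{quote}

\begin{theo}\label{indep}\mbox{}
\begin{enumerate}
\item For each $m$, $\CA2$ proves that the convex patterns of order $3$ whose $<_3$-chains have at most $m$ points are well-quasi-ordered under coverings.
\item $\CA2$ does not prove that the convex patterns of order $3$ are well-quasi-ordered under coverings, even if a true $\Sigma^1_1$-sentence is added as an axiom.
\item $\CA2$ does not prove {\rm(FF)}.
\end{enumerate}
\end{theo}

A pattern with $m$ points has a covering into every $<_3$-chain with $m$ points. Hence the statement in part 2 is equivalent to the statement in part 1 with $m$ universally quantified. In this sense $\CA2$ is the exact threshold.

\subsection*{\boldmath The structure $\Rthree$\unboldmath}

The structure $\Rthree=(\mathrm{Ord};\le,\le_1,\le_2,\le_3)$ is defined by recursion on $\beta$: the relation $\alpha\le_k\beta$ holds if $\Rthree\res\alpha$ is a $\Sigma_k$-elementary substructure of $\Rthree\res\beta$. Its analogue of order $2$ is described completely in \cite{W21}, as a preparation for the study of $\Rthree$, and its patterns denote the ordinals below the proof-theoretic ordinal of $\CA1$ \cite{CW12,W18}. For a pattern $P$ of order $3$, let $o(P)$ be the least $\gamma$ such that $P$ has a covering into $\Rthree\res\gamma$.

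\begin{theo}\label{ordinal}
The set of ordinals $o(P)$, where $P$ is a convex pattern of order $3$, has order type at least the proof-theoretic ordinal of $\CA2$.
\end{theo}

It is suggested in \cite{W21} that patterns of all finite orders correspond to the set theories of $\Pi_m$-reflection. Since $\CA2$ proves that the union of those theories has a well-founded model, order $3$ already goes beyond them. We do not prove an upper bound for $\Rthree$, nor do we determine the strength of Theorem \ref{wqo} for $n\ge4$.

\subsection*{Origin of the methods}

The proof of Theorem \ref{wqo} develops the minimal bad sequence arguments of Nash-Williams \cite{NW63} and K\v r\'\i\v z \cite{K89}, from whom we take the use of sequences with increasing ordinal labels. Our trees have no such labels at the outset: we assign them to the points cut away during the proof. The formalization uses $\beta_2$-models as in \cite{FPS23}.

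The lower bound does not use an existing ordinal notation system. It is a direct consistency proof, which combines reduction steps in the manner of Gentzen \cite{G38} with least witnesses as in Ackermann \cite{A40}. The passage from $\Pi^1_2$-comprehension to stable ordinals is standard and underlies Rathjen's ordinal analysis \cite{R05}. Our copying step is related to Buchholz's hydra \cite{B87} and to Towsner's uniform operations on proofs \cite{T24}. Lemmas \ref{reflect} and \ref{copy} are Carlson's downward reflection \cite{C09}, in the form that Hunter \cite{H23} used with stable ordinals for Bashicu's matrices. Coding recursion by the lost positions of an order-invariant game is an idea from H.~Friedman's work on concrete incompleteness.

\subsection*{Organization of this article}

Section \ref{prelim} collects the facts we need, in particular about $\Rthree$. Section \ref{wqosec} proves Theorem \ref{wqo} and part 1 of Theorem \ref{indep}. The later sections, which establish the lower bounds, do not depend on it. Section \ref{termsec} introduces three rewriting steps that produce bad sequences of convex patterns. Section \ref{gamesec} reduces $\CA2$ to a universal theory $\U$. Section \ref{refsec} turns an inconsistency of $\U$ into an infinite rewriting sequence, and Section \ref{indsec} applies G\"odel's second incompleteness theorem.

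\section{Preliminaries}\label{prelim}

A sequence $(x_i)$ in a quasi-order is \emph{bad} if there are no $i<j$ with $x_i\le x_j$. A well-quasi-order has no infinite bad sequence. By Higman's lemma \cite{H52}, which is provable in $\mathrm{ACA}_0$, the finite sequences over a well-quasi-order are well-quasi-ordered under termwise domination by a subsequence.

We write $\Th$ for $\CA2$. Its proof-theoretic ordinal is the supremum of the order types of the primitive recursive well-orders that it proves to be well-founded. The theory $\Th$ contains $\mathrm{ATR}_0$. It proves that every set lies in a countable coded $\beta_2$-model, that is, an $\omega$-model for which $\Sigma^1_2$-formulas are absolute \cite[VII.6.9, VII.7.4]{S09}.

\head{Example.} For a permutation $\pi$ of $\{1,\ldots,m\}$, take points $a_1<\ldots<a_m<b_1<\ldots<b_m$. Let the $a_i$ form a $<_2$-chain, let $a_i<_1b_j$ always, and let $a_i<_2b_j$ for $i\le\pi(j)$. Let the only $<_3$-pairs be $a_{\pi(j)}<_3b_j$. This is a pattern of order $3$. A covering between two such patterns induces an embedding of the corresponding pairs of linear orders, and these are not well-quasi-ordered \cite{L76}. So convexity cannot be omitted from Theorem \ref{wqo}. Carlson already points to this obstruction in \cite{C16b}.

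\medskip
The ordinals $\alpha<\omega_1$ with $\Rthree\res\alpha\prec\Rthree\res\omega_1$ form an infinite $<_3$-chain. Hence $o(P)$ is defined for every pattern $P$ of order $3$.

\begin{lem}\label{reflect}
Let $\alpha<_k\beta$ in $\Rthree$, where $1\le k\le3$, and let $X\subseteq\alpha$ and $Y\subseteq[\alpha,\beta)$ be finite. There is an isomorphism $g$ of $X\cup Y$ onto a subset of $\alpha$ that fixes $X$ pointwise and satisfies $g(y)\le_j\alpha$ whenever $y\in Y$, $1\le j<k$ and $y\le_j\beta$.
\end{lem}
\proof It suffices to find, for $1\le j<k$, a $\Pi_j$-formula $\chi_j(y)$ that defines $y\le_j\gamma$ in $\Rthree\res\gamma$ for both $\gamma=\alpha$ and $\gamma=\beta$. The existence of a suitable copy of $Y$ is then a $\Sigma_k$-statement about $X$, true in $\beta$ and hence in $\alpha$.

Let $k\ge2$. By $\Sigma_1$-elementarity $\alpha$ is a limit ordinal, and by $\Sigma_2$-elementarity so is $\beta$. We can therefore take $\chi_1(y):\equiv\forall z\,(y\le z\to y\le_1z)$.

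Let $k=3$. For each $x<\alpha$ the formula $\exists y\,(x<y\wedge\chi_1(y))$ holds in $\beta$, with witness $\alpha$. Its universal closure thus holds in $\alpha$ and, being $\Pi_3$, in $\beta$. So the ordinals $z<_1\gamma$ are cofinal in $\gamma$. Take
\[\chi_2(y):\equiv\forall z\,(y\le z\wedge\chi_1(z)\to y\le_2z).\]
If $y\le_2\gamma$ and $y\le z\le_1\gamma$, then $y\le_2z$. Conversely, $\chi_2(y)$ implies $y\le_2\gamma$, because a $\Sigma_2$-sentence holds in $\gamma$ exactly if it holds in all sufficiently large $z<_1\gamma$. \qed

\begin{lem}\label{copy}
Let $h$ be a covering of a pattern $P$ into $\Rthree$. Let $e$ be the last point of $P$, let $a<_ke$, and put $G=\{b\mid b<a\}$ and $B=\{b\mid a\le b<e\}$. For every $m$ there are coverings $h_1,\ldots,h_m$ of $G\cup B$ that agree with $h$ on $G$, such that $h_1[B]<\ldots<h_m[B]<h(e)$ and
\[h_i(b)\le_jh_{i'}(a)\quad\mbox{whenever } i<i',\ b\in B,\ 1\le j<k\mbox{ and }b\le_je.\]
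\end{lem}
\proof Let $h_i=g\circ h$, where $g$ comes from Lemma \ref{reflect} with $\alpha=h(a)$, $\beta=h(e)$, $Y=h[B]$ and $X=h[G]\cup h_1[B]\cup\ldots\cup h_{i-1}[B]$. For $b$ and $j$ as stated we get $h_i(b)\le_j\alpha$. At a later stage $i'$ the isomorphism $g$ fixes $h_i(b)$ and sends $\alpha$ to $h_{i'}(a)$. \qed

\section{Well-Quasi-Ordering of Convex Patterns}\label{wqosec}

Adding a root reduces Theorem \ref{wqo} to its second assertion. Suppose, toward a contradiction, that $(P_i)_{i<\omega}$ is a sequence of $Q$-labelled convex trees of order $n$ that is bad for infimum-preserving coverings.

\subsection{States}

A \emph{state} $x$ of \emph{index} $i$ consists of a point $v_x\in P_i$ and a map $\mu_x$ from $\{a\mid a<_1v_x\}$ to the countable ordinals. Let $P_x=\{w\mid v_x\le_1w\}$. For $w\in P_x$ and $2\le j\le n$ put
\[\ell_j(x,w)=\max\bigl(\{0\}\cup\{\mu_x(a)\mid a<_1v_x,\ a<_jw\}\bigr),\qquad \ell_j(x)=\ell_j(x,v_x).\]
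By convexity $\ell_j(x,w)\le\ell_j(x)$, and equality holds if $v_x\le_jw$.

\begin{defi} Let $x,y$ be states and $1\le k\le n$.
\begin{enumerate}
\item $x\sqsubseteq y$ if there is an infimum-preserving covering $f:P_x\to P_y$ with $\ell_j(x,w)\le\ell_j(y,f(w))$ for all $w$ and $j$.
\item $x\le^ky$ if $\ell_j(x)\le\ell_j(y)$ for $2\le j\le k$.
\item $x\to_ky$ if $x$ and $y$ have the same index, $v_x<_kv_y$, the map $\mu_y$ extends $\mu_x$, and, in case $k<n$, no $a\in P_x$ satisfies $a<_{k+1}v_y$.
\item $x\Rightarrow_ky$ if $x=y$ or $x\to_ky$.
\end{enumerate}
\end{defi}

\begin{lem}\label{steps}
Let $x\to_ky$.
\begin{enumerate}
\item[a)] We have $x\le^ky$, and $\ell_j(y)\le\ell_j(x)$ for $j>k$.
\item[b)] If $z\le^kx$ and $z\sqsubseteq y$, then $z\sqsubseteq x$.
\item[c)] If $y\to_jz$ with $j\le k$, then $x\to_lz$ for some $l$ with $j\le l\le k$. In particular, $\to_k$ is transitive.
\end{enumerate}
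\end{lem}
\proof a) For $j\le k$, every $<_j$-predecessor of $v_x$ is one of $v_y$. For $j>k$, every $<_j$-predecessor of $v_y$ lies outside $P_x$, and by convexity it is a $<_j$-predecessor of $v_x$.

b) We check that a covering witnessing $z\sqsubseteq y$ also witnesses $z\sqsubseteq x$. Let $w\in P_y$. If no $a\in P_x\setminus P_y$ has $a<_jw$, then $\ell_j(x,w)=\ell_j(y,w)$. If there is such an $a$, convexity gives $a<_jv_y$, so $j\le k$. Then $v_x\le_ja<_jw$, whence $\ell_j(x,w)=\ell_j(x)\ge\ell_j(z)$. The last ordinal bounds all values $\ell_j(z,\cdot)$.

c) We have $v_x<_jv_z$. Let $l\le k$ be maximal with $v_x<_lv_z$, and suppose that $a\in P_x$ has $a<_{l+1}v_z$. As $l+1>j$, we have $a\notin P_y$, so $a<_{l+1}v_y$ by convexity. Hence $l+1\le k$ and $v_x\le_{l+1}a<_{l+1}v_z$, contrary to the choice of $l$. \qed

\subsection{Minimal bad sequences}

In this section a \emph{sequence} is a family $X=(X_i)_{i\in I}$, where $I\subseteq\omega$ is infinite and $X_i$ is a state of index $i$. Badness refers to $\sqsubseteq$. We call $X$ \emph{regular} if $X_i\le^nX_{i'}$ for $i<i'$. Every sequence has a regular subsequence. ``Almost all'' means all but finitely many.

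A sequence $Y$ is a \emph{$k$-refinement} of $X$ if $X_i$ is defined and $X_i\to_kY_i$ for every index $i$ of $Y$. We write $Y\preceq_kX$ if $X_i$ is defined and $X_i\Rightarrow_kY_i$ for almost all indices $i$ of $Y$. This relation is transitive. We call $X$ \emph{$k$-minimal} if it is bad and has no bad $j$-refinement with $1\le j\le k$. This property passes to subsequences, and $0$-minimal just means bad.

\begin{lem}\label{stay}
Let $X$ be $(k-1)$-minimal and $Z\preceq_jY\preceq_kX$, where $j\le k$. If every subsequence of $Z$ has a bad subsequence, then $Z\preceq_kX$.
\end{lem}
\proof By Lemma \ref{steps} c), for almost all indices $i$ of $Z$ we have $X_i=Z_i$ or $X_i\to_lZ_i$ for some $l\le k$. If some $l<k$ occurred infinitely often, $X$ would have a bad $l$-refinement. \qed

\begin{lem}\label{minimal}
Let $1\le k\le n$. For every $(k-1)$-minimal $X$ there is a $k$-minimal $H\preceq_kX$.
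\end{lem}
\proof We use induction on $k$. Write $\preceq$ for $\preceq_k$, and call the $(k-1)$-minimal sequences \emph{reservoirs}. For any sequence $Y$ let
\[E(Y)=\{z\mid z\le^kY_i\mbox{ and }z\not\sqsubseteq Y_i\mbox{ for almost all }i\}.\]
By Lemma \ref{steps} a) and b), $Y'\preceq Y$ implies $E(Y)\subseteq E(Y')$. If $Y$ is regular and bad, all its terms lie in $E(Y)$.

A state $z$ is \emph{$j$-locked} at a reservoir $R$ if there are no $l\le j$, reservoir $R'\preceq R$ and $z'\in E(R')$ with $z\to_lz'$. It is then $j$-locked at every reservoir $R'\preceq R$ as well.

\head{Step 1.} \emph{Let $j\le k$, let $R$ be a reservoir and $z\in E(R)$. There are a reservoir $R'\preceq R$ and a chain
\[z=z^0\Rightarrow_1z^1\Rightarrow_2\ldots\Rightarrow_jz^j\]
of states in $E(R')$ such that $z^j$ is $j$-locked at $R'$.}

We use a side induction on $j$, the case $j=0$ being trivial. Take such a chain up to $y=z^{j-1}$, which is $(j-1)$-locked at $R'$. If $y$ is $j$-locked at $R'$, put $z^j=y$. Otherwise $y\to_jy^0\in E(R'')$ for some reservoir $R''\preceq R'$. The side induction hypothesis gives a reservoir $R'''\preceq R''$ and a chain $y^0\Rightarrow_1\ldots\Rightarrow_{j-1}y^{j-1}$ in $E(R''')$ whose last term is $(j-1)$-locked at $R'''$. Since $y$ is $(j-1)$-locked, Lemma \ref{steps} c) yields $y\to_jy^l$ successively for all $l<j$. Replace $y,R'$ by $y^{j-1},R'''$ and repeat. The finite tree $P_y$ shrinks each time, so the process stops at a $j$-locked state $z^j$. By transitivity $z^{j-1}\Rightarrow_jz^j$.

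\head{Step 2.} \emph{Construction of $H$.}

We choose regular reservoirs $X\succeq R^0\succeq R^1\succeq\ldots$ and indices $i_0<i_1<\ldots$, starting with a regular subsequence $R^0$ of $X$. Given $R^r$, take an index $i_r$ of $R^r$ so large that $R^s_{i_r}\Rightarrow_kR^r_{i_r}$ for all $s\le r$. Apply Step 1 with $j=k$ to $R^r_{i_r}\in E(R^r)$. Call the resulting chain $Z^0_{i_r},\ldots,Z^k_{i_r}$, and let $R^{r+1}$ be a regular subsequence of the resulting reservoir. This defines sequences $Z^0,\ldots,Z^k$ with $Z^j\preceq_jZ^{j-1}$.

We claim that $Z^j\preceq R^s$ for all $j$ and $s$. For $j=0$ this holds by the choice of the $i_r$. Assume it for $j-1$. Each term $z$ of $Z^j$ lies in some $E(R^s)$, hence in $E(Z^{j-1})$. By Lemma \ref{steps} b) we have $z\not\sqsubseteq Z^j_i$ for almost all $i$. So every subsequence of $Z^j$ has a bad subsequence, and Lemma \ref{stay} proves the claim.

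Let $H$ be a bad subsequence of $Z^k$. Then $H\preceq R^s\preceq X$ for all $s$. For each term of $H$ there is $s$ such that this term lies in $E(R^s)$ and is $k$-locked at $R^s$.

\head{Step 3.} \emph{$H$ is $k$-minimal.}

Otherwise let $j\le k$ be least such that $H$ has a bad $j$-refinement $G^0$, which we may take to be regular. Then $H$ is $(j-1)$-minimal. The main induction hypothesis gives regular $l$-minimal sequences $G^l\preceq_lG^{l-1}$ for $1\le l<k$. In particular, $G^{k-1}$ is a reservoir. Repeated use of Lemma \ref{stay} shows that $G^l\preceq R^s$ for all $l<k$ and all $s$.

Put $m=\min(j,k-1)$. Lemma \ref{stay}, with $j$ in place of $k$, also shows that $G^l\preceq_jH$ for $l\le m$. Since $G^0$ is a refinement of $H$ and the trees only shrink, we can fix $i$ with $H_i\to_jz$, where $z=G^m_i$.

Let $m\le l<k$. We check that $z\le^kG^l_{i'}$ for almost all $i'$. In the coordinates up to $j$ this follows from the regularity of $G^m$ and Lemma \ref{steps} a), since any steps from $G^m$ to $G^l$ have subscripts greater than $j$. In the remaining coordinates $z$ is bounded by $H_i$, again by Lemma \ref{steps} a), and $H_i\in E(R^s)\subseteq E(G^l)$ for some $s$.

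Starting from $z\in E(G^m)$, Lemma \ref{steps} b) now gives $z\in E(G^l)$ successively for $m\le l<k$. Thus $H_i\to_jz\in E(G^{k-1})$, although $H_i$ is $k$-locked at some $R^s\succeq G^{k-1}$. Contradiction. \qed

\subsection{The theorem and its formalization}

\noindent{\bf Proof of Theorem \ref{wqo}.} The roots of the $P_i$ form a bad sequence of states. By Lemma \ref{minimal} there is a regular $n$-minimal sequence $X$. Let $\xi>0$ be a countable ordinal above all ordinals that occur in $X$. A \emph{child} of $x=X_i$ is a state $y$ such that $v_y$ is an immediate $<_1$-successor of $v_x$ and $\mu_y$ extends $\mu_x$ by $v_x\mapsto\xi$. Then $x\to_ky$ for some $k$.

The children of all the $X_i$ together are well-quasi-ordered by $\sqsubseteq$. Indeed, a bad sequence of them would have a subsequence with increasing indices and constant $k$, which would be a bad $k$-refinement of $X$.

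By Higman's lemma there are $x=X_i$ and $x'=X_{i'}$, with $i<i'$, such that the label of $v_x$ is at most that of $v_{x'}$ and the children of $x$ are $\sqsubseteq$-below distinct children of $x'$, in order. Let $f$ be the union of the witnessing maps, extended by $f(v_x)=v_{x'}$. It respects $\le$, $\le_1$, infima and labels, and it preserves all relations inside the tree of a child.

Let $w\in P_y$ and $f(w)\in P_{y'}$, for children $y$ of $x$ and $y'$ of $x'$, and let $j\ge2$. If $v_x<_jw$, then $\ell_j(y,w)=\xi$, so $\ell_j(y',f(w))=\xi$ and $v_{x'}<_jf(w)$. Hence $f$ is a covering. If $v_{x'}<_jf(w)$, regularity gives $\ell_j(x,w)\le\ell_j(x)\le\ell_j(x')=\ell_j(x',f(w))$, and the same holds for $w=v_x$. Otherwise $\ell_j(x,w)=\ell_j(y,w)\le\ell_j(y',f(w))=\ell_j(x',f(w))$. So $x\sqsubseteq x'$, contradicting the badness of $X$. \qed

\noindent{\bf Proof of Theorem \ref{indep}, part 1.} We first show that $\Th$ proves Lemma \ref{minimal} for $k=1,2$. Code countable ordinals by well-orders. Since countably many well-orders can be compared simultaneously in $\mathrm{ATR}_0$, the notions of state, sequence, $\to_l$, $\preceq_l$, bad, regular and $z\in E(Y)$ are $\Delta^1_2$.

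If $x\to_1y$, then by convexity no ordinal newly assigned by $\mu_y$ enters any $\ell_j(y,w)$. In the definition of $1$-minimality we may therefore set all new ordinals to $0$ and quantify over sequences of points only. So $1$-minimality is $\Pi^1_1$ in the table of comparisons, and hence $\Delta^1_2$. For $k\le2$ it follows that being a reservoir is $\Delta^1_2$ and being $j$-locked is $\Pi^1_2$.

Take a countable coded $\beta_2$-model containing $(P_i)$ and $X$. These notions are absolute for it. It contains regular subsequences of its sequences, and witnesses whenever one of its states fails to be locked at one of its reservoirs. Thus Step 1 holds with all states and reservoirs taken from the model, by an induction that is arithmetical in its code. The choices in Step 2 are made by taking least indices in the model. The remaining verifications are carried out outside the model and need only $\mathrm{ATR}_0$ and the lemma for smaller $k$.

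Now let $n=3$, and suppose that all $<_3$-chains in the $P_i$ have at most $m$ points. Take a $2$-minimal sequence. If it has a bad $3$-refinement, then it has a $2$-minimal $3$-refinement, by Lemma \ref{stay} and the cases $k=1,2$ of Lemma \ref{minimal}. The points $v_x$ in successive $3$-refinements form $<_3$-chains, so after fewer than $m$ repetitions we reach a $3$-minimal sequence. As $m$ is fixed, no induction is needed here. The final argument above goes through in $\mathrm{ATR}_0$. \qed

\section{Terms and their Patterns}\label{termsec}

\emph{Terms} and \emph{contexts} are generated as follows, where $r$ is a variable and $n<\omega$:
\begin{align*}
s,t&::=\ \emptyset\ \mid\ \star\ \mid\ \lambda r.t\ \mid\ \down rt\ \mid\ \br{t;r,n}+s,\\
C,D&::=\ \Box\ \mid\ \lambda r.C\ \mid\ \down rC\ \mid\ \br{t;r,n}+C.
\end{align*}
We omit a final $+\,\emptyset$. The operator $\lambda r$ binds $r$, and bound variables are renamed so as to be distinct. The hole $\Box$ of a context is always at its right end.

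Each term determines an ordered forest.
\begin{itemize}
\item The forest of $\emptyset$ is empty, and that of $\star$ is a single point.
\item The terms $\lambda r.t$ and $\down rt$ add a root to the forest of $t$, called a \emph{binder} and an \emph{$r$-drop}, respectively.
\item The term $\br{t;r,n}+s$ gives a tree followed by the forest of $s$. The root of this tree is a \emph{bracket}. Its subtrees are those of the forest of $t$, followed by $n+1$ leaves called \emph{$r$-pointers}.
\end{itemize}
In a closed term we identify each variable with its binder. The variables in scope at any place are then linearly ordered by $<$.

\begin{defi}
For a closed term $t$, the pattern $P(t)$ consists of the points of its forest, with the depth-first order $\le$, the ancestor relation $\le_1$, and the following relations.
\begin{itemize}
\item $a<_2b$ if $a$ is a binder, $a<_1b$, and $b$ is not an $r$-pointer with $r<a$.
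\item $a<_3b$ if $a$ is a binder, $a<_1b$, $b$ is not a pointer, and no $c$ with $a<_1c\le_1b$ is an $r$-drop with $r\le a$.
\end{itemize}
\end{defi}

Both relations are transitive and convex, so $P(t)$ is a convex pattern of order $3$. Deleting a bracket together with its pointers does not change the relations among the other points. We write $o(t)$ for $o(P(t))$.

\begin{defi}
For closed terms, $t_0\rhd t_1$ holds if $t_1$ results from $t_0$ by one of the following replacements in the hole of a context.
\begin{enumerate}
\item[\rm(S1)] $\br{t;r,n}+s$ becomes $\br{t;r',n'}+t$, where $r'$ is in scope and $(r',n')<(r,n)$ lexicographically.
\item[\rm(S2)] $\lambda r'.C[\br{t;r'',1}]$ becomes $\br{u;r,0}+u$, where $u=\lambda r'.C[t]$, $r$ is in scope, and $r<r'\le r''$.
\item[\rm(S3)] $\lambda r.C[\br{t;r,0}+D[\star]]$ becomes $\lambda r.C[\br{t;r,0}+D[\down ru]]$, where $u$ is a renamed copy of $\lambda r.C[\br{t;r,0}]$. Here the displayed $\star$ must satisfy $r<_3\star$.
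\end{enumerate}
\end{defi}

\begin{lem}\label{descent}
If $t_0\rhd t_1$, then $o(t_1)<o(t_0)$.
\end{lem}
\proof In (S1) we may assume $s=\emptyset$, since deleting $s$ does not increase $o$. Let $h$ be a covering of $P(t_0)$ into $\Rthree\res o(t_0)$, and let $e$ be the last point. We cover $P(t_1)$ below $h(e)$ by means of Lemma \ref{copy}, using $h$ on $G$.

\head{Case 1:} (S1) with $r'=r$. Let $a$ be the bracket and $k=1$. Map the new bracket, its copy of $t$ and its $n'+1\le n$ pointers by $h_1$. Map the second copy of $t$ by $h_2$.

\head{Case 2:} (S1) with $r'<r$. By Case 1 it suffices to treat the replacement of $\br{t;r,n}$ by $\br{t;r',n'+1}$. Let $a=r$ and $k=2$. Map the remaining old points by $h_1$, and the new pointers to $h_2(a),\ldots,h_{n'+3}(a)$. An ancestor of a new pointer is either an ancestor of $a$ or a point $b\in B$ with $b<_1e$, so $\le_1$ is preserved. The $<_2$-predecessors of a new pointer are binders $\le_1r'$, and these are $<_2a$. It has no $<_3$-predecessors.

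\head{Case 3:} (S2). Let $a=r'$ and $k=2$; we have $a<_2e$ because $r'\le r''$. The points of $u$ form a subset of $B$. Map the new bracket to $h_1(a)$, the first copy of $u$ by $h_2$, the new pointer to $h_3(a)$, and the second copy of $u$ by $h_4$. A relation from a point of $G$ to the new bracket or pointer also holds from that point to $a$. The bracket has no $<_2$-successors, and $h_1(a)\le_1h_2(a),h_3(a)$.

\head{Case 4:} (S3). Let $a=r$ and $k=3$. Map $G\cup B$ by $h_1$ and the new drop $d$ to $h_2(a)$. Each point of $u$ is a copy $b^*$ of some $b\in B$, and we map it to $h_3(b)$. Relations within $u$ are preserved. The point $d$ has no $<_2$-successors, and $h_2(a)\le_1h_3(a)\le_1h_3(b)$. It remains to check the relations from old points to new ones.

Let $c\in G$. If $c<_jd$, then $c<_ja$ by convexity. If $c<_jb^*$, then $c<_jb$. For $j=3$ this holds because each drop between $c$ and $b$ lies, itself or as a copy, between $c$ and $b^*$.

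Let $c\in B$ be a $<_j$-predecessor of $d$ or of $b^*$. The drop $d$ forces $j\le2$, and then $c<_je$. So $h_1(c)\le_jh_2(a)$ and $h_1(c)\le_jh_3(a)$. If $c<_jb^*$, then also $a\le_jb$: for $j=2$ this could fail only if $b$ were a pointer whose variable is bound in $G$, which excludes $c<_2b^*$. Hence $h_1(c)\le_jh_3(b)$. \qed

Let $\rhd^+$ be the transitive closure of $\rhd$. A covering of $P$ into $P'$ gives $o(P)\le o(P')$, so we obtain:

\begin{cor}\label{theta}
The following $\Pi^0_1$-sentence $\theta$ is true: if $t\rhd^+t'$, then $P(t)$ has no covering into $P(t')$.
\end{cor}

\section{\boldmath A Game for $\Pi^1_2$-Comprehension\unboldmath}\label{gamesec}

In this section and the next we fix a $\Sigma^1_1$-sentence $\sigma$ and assume that it holds. By Skolemization there is a universal sentence $\sigma'$ of arithmetic with finitely many new function symbols $\vec f$ such that $\mathrm{ACA}_0$ proves $\sigma\leftrightarrow\exists\vec f\,\sigma'$. Fix functions $\vec f$ satisfying $\sigma'$. If $\sigma$ is $\Pi^0_1$, only bounded quantifiers are Skolemized, and we take $\vec f$ to be polynomially bounded.

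\subsection{The theory $\U$}

A \emph{level} is a nonnegative rational. Levels are kept disjoint from the \emph{numbers} $0,1,\ldots$, and the least level is written $\mathbf 0$. Let $A$ be the set of all nested pairs built from numbers and levels, including these themselves. Tuples are nested to the right. For $a\in A$, let $\supp(a)$ consist of $\mathbf 0$ and the levels occurring in $a$, and let $|a|=\max\supp(a)$. Let $\|a\|$ be the largest number occurring in $a$, or $0$ if there is none. The same notation applies to finite subsets of $A$.

The language $L_0$ has symbols for $0,1,\mathbf 0$, the sets of numbers and of levels, their orders, pairing, projections, $|\cdot|$, addition, multiplication and $\vec f$. Functions take the value $0$ on unsuitable arguments. Let $(\varphi_e(a,q))_{e<\omega}$ enumerate the quantifier-free $L_0$-formulas in two variables. We regard the elements of $A$ as positions of a game.
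\begin{itemize}
\item $\Acc(a,q)$ holds if $a=(e,c)$ for a number $e$ and some $c$, and $\varphi_e(a,q)$ is true.
\item There is a \emph{move} $p\mv q$ if $p=(x,a)$, where $x$ is a level, $|a|<x$, $|q|<x$ and $\Acc(a,q)$.
\item The \emph{norm} $\nu(q)$ is $(y,n)$ if $q=(x,e,c,(y,n))$ with a level $y$ and a number $n$. Otherwise it is $(\mathbf 0,0)$.
\end{itemize}
Norms are ordered lexicographically, so $p\mv q$ implies $\nu(q)<(|p|,0)$. Let $\mathcal A$ be the $L_0$-structure on $A$ expanded by $\Acc$ and $\nu$. Every order automorphism of the levels induces an automorphism of $\mathcal A$. No function of $\mathcal A$ produces a level outside the supports of its arguments.

\begin{defi}
Add a unary function symbol $w$ and constants $\kappa_1,\kappa_2,\ldots$ Call $p$ {\bf lost} if $w(p)=p$, and {\bf won} otherwise. The universal theory $\U$ has the following axioms.
\begin{enumerate}
\item[\rm(U1)] All universal sentences true in $\mathcal A$. The $\kappa_i$ are levels, and $\mathbf 0<\kappa_1<\kappa_2<\ldots$
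\item[\rm(U2)] If $p$ is won, then $p\mv w(p)$ and $w(p)$ is lost.
\item[\rm(U3)] If $p\mv q$ and $q$ is lost, then $p$ is won and $\nu(w(p))\le\nu(q)$.
\item[\rm(U4)] If $|a|<\kappa_i$, $\Acc(a,q)$ and $q$ is lost, then $(\kappa_i,a)$ is won.
\end{enumerate}
\end{defi}

By (U2) and (U3), a position is won exactly if it has a move to a lost one. In (U4) there is no bound on $|q|$, which makes $\kappa_i$ behave like a stable ordinal.

\subsection{Interpreting comprehension}

\begin{prop}\label{model}
If $\U$ is consistent, then so is $\Th+\sigma$.
\end{prop}
\proof Work in a countable model of $\U$. The elements $a$ with $|a|<\kappa_i$ for some $i$ form a substructure, so we may assume that the $\kappa_i$ are cofinal in the levels.

\emph{Bounded formulas} are built from atomic $L_0$-formulas and formulas ``$\tau$ is lost'' by Boolean operations and quantifiers $\exists v\,(|v|\le|\tau|\wedge\ldots)$. Here $\tau$ is an $L_0$-term, which in a quantifier does not contain $v$. Quantifiers over numbers are bounded.

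\head{Step 1: Representation.} \emph{For every bounded $\psi(c,u)$ there are $d\ge1$ and $e$ such that, for all levels $x_1<\ldots<x_d$ and all $c,u$ with $|c|,|u|<x_1$, the position
\[[\psi](c,u;\vec x):=(x_d,\,e,\,(c,x_1,\ldots,x_{d-1}),\,u)\]
is won if and only if $\psi(c,u)$ holds.}

Up to equivalence, bounded formulas are generated by the four clauses below. In each we choose $e$ so that the position has exactly the stated moves. A quantifier-free formula can describe them, since all data are recovered from $a$ and $q$ by projections. In the last two clauses $d$ exceeds the values for the subformulas, whose positions use initial segments of $\vec x$.
\begin{itemize}
\item If $\psi$ is a quantifier-free $L_0$-formula, there is a move to the number $0$ if $\psi$ holds, and no move otherwise. Note that $0$ is lost.
\item If $\psi$ is ``$\tau(c,u)$ is lost'', the only move is to $\tau(c,u)$.
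\item If $\psi$ is $\neg\psi_0\vee\neg\psi_1$, the moves are to $[\psi_0](c,u;\vec x)$ and $[\psi_1](c,u;\vec x)$.
\item If $\psi$ is $\exists v\,(|v|\le|\tau(c,u)|\wedge\neg\psi_0(c,(u,v)))$, the moves are to the positions $[\psi_0](c,(u,v);\vec x)$ with $|v|\le|\tau(c,u)|$.
\end{itemize}

\head{Step 2: Least witnesses.} \emph{If $\psi$ is bounded and $\psi(c,(y,n))$ holds for some level $y$ and number $n$, there is a least such pair.}

Let $z$ be the level in one such pair, and choose increasing levels $\vec x,x$ above $|c|$ and $z$. For suitable $e$, the moves from $p=(x,e,(c,z,\vec x))$ lead exactly to the positions $[\neg\psi](c,(y,n);\vec x)$ with $y\le z$. Such a position has norm $(y,n)$, and it is lost exactly if $\psi(c,(y,n))$ holds. So $\nu(w(p))$ is the least pair.

\head{Step 3: Reflection.} \emph{If $\psi$ is bounded, $|c|<\kappa_i$ and $\exists u\,\psi(c,u)$, there is a witness $u$ with $|u|<\kappa_i$.}

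Choose $e$ so that, for $a=(e,c)$, the relation $\Acc(a,q)$ says that $q$ has the form $[\neg\psi](c,u;\vec x)$ with $|c|,|u|<x_1<\ldots<x_d$. Such a $q$ is lost exactly if $\psi(c,u)$ holds, and by assumption a lost one exists. By (U4) and (U2) there is a lost one with $|q|<\kappa_i$.

\head{Step 4: Sets.} Let $b\cdot u$ be an $L_0$-term with $(x,e,c)\cdot u=(x,e,c,u)$. For any element $b$, let $X_b$ be the set of numbers $n$ such that $b\cdot n$ is won. The numbers and the sets $X_b$ form a structure $\mathcal N$ for second order arithmetic. Arithmetical formulas with set parameters translate into bounded formulas. By Step 1, every set of numbers defined by a bounded formula with parameters is some $X_b$. The basic axioms of arithmetic and $\sigma'$ hold by (U1), and set induction holds by Step 2. Hence $\mathcal N\models\mathrm{ACA}_0+\sigma$.

\head{Step 5: Ranks.} Let $\pi(m,n)=(m+n)^2+m$, and write $m<_bn$ for $\pi(m,n)\in X_b$. For levels $|b|<y<x$ and numbers $m,n$ consider the positions
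\[p_0(x,y,b,n)=(x,e,(0,y,b),n),\qquad p_1(y,b,n,m)=(y,e,(1,m,b),n).\]
We choose a single $e$ that gives them exactly the following moves. There is no circularity, since $\varphi_e(a,q)$ can read $e$ off from $a$.
\begin{itemize}
\item From $p_0(x,y,b,n)$ to $p_1(y,b,n,m)$, for every number $m$.
\item From $p_1(y,b,n,m)$ to $b\cdot\pi(m,n)$, and to $p_0(x',y',b,m)$ for all levels $|b|<y'<x'<y$.
\end{itemize}
Let $\rho(b,n,y)$ be the bounded formula stating that $p_0(x',y',b,n)$ is lost for some levels $|b|<y'<x'<y$. Then
\begin{equation}\label{rank}
p_0(x,y,b,n)\mbox{ is lost}\quad\Leftrightarrow\quad\forall m\,(m<_bn\to\rho(b,m,y)).
\end{equation}
We claim that $<_b$ is well-founded in $\mathcal N$, in the sense that every nonempty set has a minimal element, if and only if $\exists y\,\forall n\,\rho(b,n,y)$.

Assume the latter and let $Z$ be a nonempty set of $\mathcal N$. By Step 2 take the least $y$ such that $\rho(b,n,y)$ holds for some $n\in Z$. By (\ref{rank}) there is $y'<y$ with $\rho(b,m,y')$ for all $m<_bn$. So $n$ is minimal in $Z$.

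Conversely, let $<_b$ be well-founded and $|b|<\kappa_i$. If the set $\{n\mid\neg\rho(b,n,\kappa_i)\}$ is nonempty, it has a minimal element $n$. By (\ref{rank}), $p_0(\kappa_{i+1},\kappa_i,b,n)$ is lost. Step 3, with the pair of levels as witness, gives $\rho(b,n,\kappa_i)$, a contradiction.

\head{Step 6: Comprehension.} By Kleene's normal form, every $\Sigma^1_2$-formula is equivalent in $\mathrm{ACA}_0$ to one of the form
\[\exists Y\,\exists Z\,(Z\mbox{ is a well-founded relation}\wedge\chi(n,Y,Z)),\]
where $\chi$ is arithmetical and may have parameters. By Step 5 this is equivalent in $\mathcal N$ to $\exists u\,\psi((c,n),u)$, with $\psi$ bounded and $c$ collecting the parameters. Fix $\kappa_i>|c|$. By Step 3 the quantifier can be restricted to $|u|<\kappa_i$, for all numbers $n$ at once. The resulting formula is bounded, so it defines a set. Hence $\mathcal N\models\Th+\sigma$. \qed

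\section{Refutations and their Reduction}\label{refsec}

Throughout this section we assume that $\U$ is inconsistent. By Herbrand's theorem there are finitely many closed instances of (U2)--(U4), with constants among $\kappa_1,\ldots,\kappa_m$, such that one of them fails whenever $\mathcal A$ is expanded by a function $w$ and $\kappa_i$ denotes the level $i$. List their subterms that begin with $w$ as $w(\tau_1),\ldots,w(\tau_J)$, with subterms first.

Fix a nondecreasing function $F$ with $F(N)\ge N$ such that the value $p$ of any $\tau_j$ satisfies $\|p\|\le F(N)$ whenever the values of $w(\tau_1),\ldots,w(\tau_{j-1})$ have $\|\cdot\|\le N$. If $\vec f$ is polynomially bounded, we take $F$ to be a polynomial. The bounds involving $\|\cdot\|$ are needed only for (FF).

\subsection{The calculus}

An \emph{assumption} is a pair $(p,\beta)$, where $p\in A$ and $\beta=(y,n)$ consists of a level and a number. Its intended meaning is that $p$ has no move to a lost position of norm less than $\beta$. So $\bar p:=(p,(|p|,0))$ means that $p$ is lost. For finite $\Gamma\subseteq A$ put
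\[\Gamma[p,q]=\Gamma\cup\{\bar q,\,(p,\nu(q))\},\]
which adds the assumption that $q$ is a lost successor of $p$ of least norm.

In the next definition $V$ is a finite set of levels, those for which (U4) may be used. The term $t$ has levels in place of its free variables. It records the shape of an argument that the assumptions in $\Gamma$ are contradictory.

\begin{defi}
The relation $V;\Gamma\vdash t$ is defined by recursion on the length of $t$. It holds in the following cases only.
\begin{description}
\item[Clash.] $V;\Gamma\vdash\star$ if there are $p,q$ with $\bar q\in\Gamma$ such that
\begin{enumerate}
\item[\rm(i)] $p\mv q$, and $(p,\beta)\in\Gamma$ for some $\beta>\nu(q)$, or
\item[\rm(ii)] $\bar p\in\Gamma$ and $p=(\kappa,a)$, where $\kappa\in V$, $|a|<\kappa$ and $\Acc(a,q)$.
\end{enumerate}
\item[Level.] $V;\Gamma\vdash\lambda r.t$ if $V\cup\{x\};\Gamma\cup\{x\}\vdash t[x/r]$ for some level $x>|\Gamma|$.
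\item[Drop.] $V;\Gamma\vdash\down xt$ if $\{\kappa\in V\mid\kappa<x\};\Gamma\vdash t$.
\item[Ask.] $V;\Gamma\vdash\br{t;|\Gamma|,1}$ if there is $p$ with $\supp(p)\subseteq\supp(\Gamma)$ and $\|p\|\le F(\|\Gamma\|)$ such that
\[V;\Gamma\cup\{\bar p\}\vdash t,\qquad V;\Gamma[p,q]\vdash t\ \mbox{ whenever }p\mv q.\]
\item[Try.] $V;\Gamma\vdash\br{t;\beta}+s$ if there is $p$ with $|p|=|\Gamma|$, $\supp((p,\beta))\subseteq\supp(\Gamma)$ and $\|(p,\beta)\|\le\|\Gamma\|$ such that
\[V;\Gamma\cup\{(p,\beta)\}\vdash s,\qquad V;\Gamma[p,q]\vdash t\ \mbox{ whenever }p\mv q\mbox{ and }\nu(q)<\beta.\]
\end{description}
A closed term $\lambda r.t$ is an {\bf\boldmath $N$-refutation\unboldmath} if $\emptyset;\{0,\ldots,N\}\vdash t[\mathbf 0/r]$.
\end{defi}

In Ask and Try the position $q$ ranges over all of $A$, so it may contain levels that do not occur in $\Gamma$. The term $\emptyset$ is never derivable, so the form of a derivable term determines the last rule.

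\begin{lem}\label{start}
There is a $0$-refutation.
\end{lem}
\proof Let $u_0=\star$ and $u_{j+1}=\br{u_j;r_m,1}$, and consider $\lambda r_0.\lambda r_1\ldots\lambda r_m.u_J$. Reading the rules backwards, use Level to give $r_i$ the value $i$ for $1\le i\le m$, and then use Ask $J$ times.

Along each branch we record values of $w$. At the $j$-th Ask let $p$ be the value of $\tau_j$ under the values recorded so far. If $w(p)$ is not yet recorded, record $w(p)=p$ in the first premise and $w(p)=q$ in the premise for $q$. The side conditions on $p$ are then met. For each recorded argument $p$, either $w(p)=p$ and $\bar p\in\Gamma$, or $p\mv w(p)$ and $\Gamma$ contains $\overline{w(p)}$ and $(p,\nu(w(p)))$.

At the end of the branch all values of $w$ needed in the Herbrand instances are recorded, and one instance fails. If (U2) fails at $p$, then $w(p)$ is won, and Clash (i) applies to $w(p)$ and $w(w(p))$. If (U3) fails at $p,q$, then Clash (i) applies to $p,q$. If (U4) fails, then Clash (ii) applies. \qed

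\subsection{Reduction}

We use three properties of the calculus. The first two follow by induction on $t$. The third follows by induction on $C$, using the second for the premises of Try that derive $t$.
\begin{description}
\item[Invariance.] Derivations are preserved by order automorphisms of the levels.
\item[Weakening.] If $V;\Gamma\vdash t$ and $\Delta\subseteq A$ is finite with $|\Delta|\le|\Gamma|$, then $V;\Gamma\cup\Delta\vdash t$, with the same witnesses in all rules.
\item[Replacement.] Suppose that following a derivation of $V;\Gamma\vdash C[u]$ to the hole of $C$ leads to $V';\Gamma'\vdash u$. If $|\Delta|\le|\Gamma|$ and $V';\Gamma'\cup\Delta\vdash u'$, then $V;\Gamma\cup\Delta\vdash C[u']$. Here the variables bound along the way are identified with the levels chosen for them.
\end{description}

\begin{lem}\label{reduce}
For every $N$-refutation $t_0$ there is an $F(N)$-refutation $t_1$ such that $t_0\rhd^+t_1$ and $\#P(t_1)\le3\,\#P(t_0)+N+2$.
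\end{lem}
\proof Fix a derivation for $t_0$. Its \emph{main branch} follows Level, Drop and the first premise of Try until it ends with Ask or Clash. The binders on this branch receive increasing values, beginning with $\mathbf 0$, and we identify them with their values. At each judgement $V;\Gamma\vdash u$ on the branch the following hold.
\begin{itemize}
\item $\supp(\Gamma)$ is the set of binders passed so far, $V\subseteq\supp(\Gamma)\setminus\{\mathbf 0\}$, and $\|\Gamma\|=N$.
\item Each assumption $(p,\beta)\in\Gamma$ was introduced by a Try on the branch, after the binder $|p|$ and before the next binder.
\end{itemize}
Now weaken the whole derivation by $\{0,\ldots,F(N)\}$. In each case we derive a new subterm at some place on the main branch, and Replacement then yields $t_1$.

\head{Case 1:} The branch ends with an Ask for $p$, deriving $\br{t;r'',1}$. Let $r=|p|$. We have $\|p\|\le F(N)$.

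\head{Subcase 1.1:} $r=r''$. The premises of the Ask are also the premises of a Try with $\beta=(r,0)$, which derives $\br{t;r,0}+t$. This is a step (S1).

\head{Subcase 1.2:} $r<r''$. Let $r'$ be the binder following $r$, and let $V_0;\Gamma_0\vdash\lambda r'.C[\br{t;r'',1}]$ be the judgement at $r'$. Then $|\Gamma_0|=|p|$ and $\supp(p)\subseteq\supp(\Gamma_0)$. Put $u=\lambda r'.C[t]$. Apply Replacement to the premises of the Ask, with $\Delta=\{\bar p\}$ and with $\Delta=\{\bar q,(p,\nu(q))\}$. We obtain
\[V_0;\Gamma_0\cup\{\bar p\}\vdash u,\qquad V_0;\Gamma_0[p,q]\vdash u\ \mbox{ whenever }p\mv q.\]
Try gives $V_0;\Gamma_0\vdash\br{u;r,0}+u$. This is a step (S2).

\head{Case 2:} The branch ends with Clash (i) for $(p,\beta)$ and $\bar q$. Let $V_1;\Gamma_1\vdash\br{t;\beta}+s$ be the conclusion of a Try that introduced $(p,\beta)$. Since $|q|<|p|$, the assumption $\bar q$ was introduced earlier. So $\bar q\in\Gamma_1$ and $\Gamma_1[p,q]=\Gamma_1\cup\{(p,\nu(q))\}$. The premise for $q$ can therefore serve as the first premise of a new Try with bound $\nu(q)$, whose other premises are among the old ones. We get $V_1;\Gamma_1\vdash\br{t;\nu(q)}+t$. This is a step (S1).

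\head{Case 3:} The branch ends with $V;\Gamma\vdash\star$ by Clash (ii), for $p=(\kappa,a)$ and $q$. The judgement at the binder $r$ of value $\kappa$ has the form
\[V_0;\Gamma_0\vdash\lambda r.C[\br{t;r,0}+D[\star]],\]
where the displayed bracket belongs to a Try that introduced $\bar p$. We have $|a|\le|\Gamma_0|$ and $\Gamma_0\subseteq\Gamma$. As $\kappa\in V$, no Drop between $r$ and $\star$ has a subscript $\le\kappa$. Hence $r<_3\star$ in $P(t_0)$, and $\{x\in V\mid x<\kappa\}=V_0$.

Choose a level $\kappa'>|\Gamma|$ and an automorphism that fixes all levels $\le|\Gamma_0|$ and sends $\kappa$ to $\kappa'$. Let primes on $C,D,t$ denote substitution of $\kappa'$ for $r$. By Invariance,
\[V_0\cup\{\kappa'\};\Gamma_0\cup\{\kappa'\}\vdash C'[\br{t';\kappa',0}+D'[\star]].\]
At the hole of $C'$ this derivation has a Try for $p'=(\kappa',a)$ with bound $(\kappa',0)$, say over $V_1;\Gamma_1$. Thus $V_1;\Gamma_1[p',q']\vdash t'$ whenever $p'\mv q'$.

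Now $p'\mv q$, because $\Acc(a,q)$ and $|q|\le|\Gamma|<\kappa'$. Weaken these premises by $\Gamma$, which contains $\bar q$. As in Case 2, Try yields
\[V_1;\Gamma_1\cup\Gamma\vdash\br{t';\nu(q)}+t'.\]
Replacement with $\Delta=\Gamma$ gives
\[V_0\cup\{\kappa'\};\Gamma\cup\{\kappa'\}\vdash C'[\br{t';\nu(q)}+t'].\]
Let $u$ result from this term by replacing $\kappa'$ with a new variable $r'$ and prefixing $\lambda r'$. By Level and Drop we get $V;\Gamma\vdash\down\kappa u$, and we put $\down ru$ in place of $\star$. This is a step (S3), followed by a step (S1) inside the copy. The latter is permitted because the level in $\nu(q)$ is a binder on the main branch, and so precedes $r'$.

\medskip
In Cases 2 and 3 the number in $\nu(q)$ is at most $N$. The size bound follows in every case. \qed

\section{Independence}\label{indsec}

\begin{prop}\label{main}
For every $\Sigma^1_1$-sentence $\sigma$, the theory $\Th+\sigma$ proves the following. If $\Th+\sigma$ is inconsistent, there is an infinite sequence $t_0\rhd^+t_1\rhd^+\ldots$ of closed terms. If $\sigma$ is $\Pi^0_1$, it can be chosen so that $\#P(t_i)\le s^{d^i}$ for some $s,d\ge2$, and so that the last point of each $P(t_i)$ has a $<_2$-predecessor.
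\end{prop}
\proof Sections \ref{gamesec} and \ref{refsec} can be formalized in $\mathrm{ATR}_0+\sigma$. They use Herbrand's theorem, the soundness and completeness theorems, satisfaction relations of countable structures, and the relation $\vdash$. These relations exist by arithmetical recursion along $\omega$, and all inductions are arithmetical in them. No use is made of $\Rthree$.

If $\Th+\sigma$ is inconsistent, so is $\U$, by Proposition \ref{model}. Lemmas \ref{start} and \ref{reduce}, with least codes chosen at each step, give a sequence in which $t_i$ is an $F^i(0)$-refutation. For $\sigma\in\Pi^0_1$ the function $F$ is a polynomial, and the size bound follows. In a refutation the first binder is a $<_2$-predecessor of every other point. \qed

\noindent{\bf Proof of Theorem \ref{indep}, part 2.} Let $\sigma$ be the conjunction of the given true $\Sigma^1_1$-sentence and the sentence $\theta$ of Corollary \ref{theta}. By $\theta$, a sequence $t_0\rhd^+t_1\rhd^+\ldots$ yields a bad sequence $(P(t_i))$ of convex patterns of order $3$. If $\Th+\sigma$ proved that there is no such bad sequence, it would prove its own consistency, by Proposition \ref{main}. As $\Th+\sigma$ is true, this contradicts G\"odel's second incompleteness theorem. \qed

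\noindent{\bf Proof of Theorem \ref{indep}, part 3.} It suffices to show in $\Th+\theta$ that the inconsistency of $\Th+\theta$ refutes (FF). Take $(t_i)$, $s$ and $d$ from Proposition \ref{main}, and put $s_i=s^{d^i}$. We slow the sequence down by a counter, following Friedman's method in \cite{S85}.

For $a=(a_1,\ldots,a_d)\in\omega^d$, let $W_a$ be the forest consisting of $a_1$ disjoint $<_1$-chains with $d$ points, followed by $a_2$ chains with $d-1$ points, and so on, without any $<_2$-pairs. If $W_a$ has a covering into $W_b$, then $a\le b$ lexicographically. Indeed, the longest chains must be mapped onto longest chains. If $a_1=b_1$ they exhaust them, and the argument repeats with the next length.

For $i=0,1,\ldots$ list the patterns ``$P(t_i)$ followed by $W_a$'', where $a$ runs through $\{0,\ldots,s_i-1\}^d$ in decreasing lexicographic order. Block $i$ of this list has $s_{i+1}$ members, each with at most $(1+d^2)s_i$ points. For $i\ge1$ it is preceded by at least $s_i$ patterns. Hence the list obeys the size bound of (FF) with $K=(1+d^2)s$.

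Consider a covering of a member of block $i$ into a later member, in block $j\ge i$. The last point of $P(t_i)$ has a $<_2$-predecessor, so it is mapped into $P(t_j)$, and with it all of $P(t_i)$. For $i<j$ this contradicts $\theta$. For $i=j$ the covering exhausts $P(t_i)$, so it maps $W_a$ into some $W_b$ with $b<a$, which is impossible. The list is thus an infinite bad sequence, and (FF) fails. \qed

\noindent{\bf Proof of Theorem \ref{ordinal}.} Suppose that the order type in question is less than the proof-theoretic ordinal of $\Th$. Then it embeds into a primitive recursive well-order $W$ that $\Th$ proves to be well-founded. Let $\sigma$ state that some map from the closed terms to $W$ is strictly decreasing along $\rhd$. This $\Sigma^1_1$-sentence is true by Lemma \ref{descent}. The theory $\Th+\sigma$ proves that there is no infinite $\rhd^+$-sequence. By Proposition \ref{main} it proves its own consistency, again contradicting G\"odel's theorem. \qed

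\end{document}
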